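\documentclass[a4paper,12pt,intlimits,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mom}{\mathfrak{p}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stable weak turbulence for half--wave equations]{Stable weak turbulence\\ for defocusing half--wave equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing cubic half--wave equation in finite depth,
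$i\partial_tu=D\coth(\delta D)u+|u|^2u$ on the line. We prove that, for a dense \emph{open} set of Schwartz data, a definite part of the conserved energy travels to infinite frequency, and that every $H^s$ norm with $s>\frac12$ is at least $|t|^{\frac12(s-\frac12)-\e}$ at all large times. Every nonzero datum has this behaviour once the depth, or its amplitude, is large enough. We obtain a dense open set of turbulent data for the defocusing semi--relativistic Schr\"odinger equation with any subcubic power as well. In infinite depth, we prove that the potential energy of every $H^1$ solution tends to zero.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem of weak turbulence beyond the cubic Szeg\H{o} equation.}

Bourgain \cite{Bou00} asked whether smooth solutions of defocusing Hamiltonian equations can have unbounded Sobolev norms, and how fast these norms can grow. For the cubic Schr\"odinger equation, large finite growth was obtained in \cite{CKSTT10}, unbounded trajectories on a waveguide in \cite{HPTV15}, and infinite cascades on the square torus very recently in \cite{Ch26b}.

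The cubic Szeg\H{o} equation $i\partial_tu=\Pi(|u|^2u)$ of G\'erard and Grellier \cite{GG10}, where $\Pi$ projects onto nonnegative frequencies, is an integrable model for this question. Its unbounded trajectories are generic in the sense of Baire, on the circle \cite{GG17} and on the line \cite{GP22}. They are not stable, because bounded trajectories are dense too \cite{GG10}, \cite{Poc11}. On the line, G\'erard and Grellier \cite{GG26} have now proved that a solution with simple positive Lax spectrum decouples in $H^{\frac12}$ into solitons and traveling breathers.

The Szeg\H{o} flow is also the resonant approximation of the cubic half--wave equation \cite{GG12}, \cite{Poc13}, and one would like to know what its dynamics predicts for the latter. A transient turbulent regime was constructed for the focusing half--wave equation on the line in \cite{GLPR18}, and infinite cascades for the defocusing one on the torus in \cite{Ch26a}. Open sets of turbulent data are known in two related situations. One is the damped Szeg\H{o} equation \cite{GG20}, which is not Hamiltonian. The other is the logarithmic Schr\"odinger equation \cite{CG18}, whose energy is not bounded below by any Sobolev norm. To our knowledge, no such open set was known for a defocusing Schr\"odinger type equation whose conserved energy controls a Sobolev norm of positive order.

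This paper exhibits dense open sets of this kind. Its starting point is a feature of the resolution in \cite{GG26}: every soliton or breather moves to the right, at a velocity proportional to its mass. In a defocusing half--wave equation, this velocity is added to the limiting group velocity $1$. So the nonlinearity pushes the momentum out of the light cone, whereas the mass cannot follow. The momentum must then be carried by less and less mass, that is, by higher and higher frequencies. We turn this heuristic picture into two differential inequalities, which use neither integrability nor smallness.

\subsection{The setting of the half--wave equations on the line}

We write $\hat f(\xi)=\int_\R f(x)\mathrm e^{-ix\xi}dx$, $D=-i\partial_x$, $\la x\ra=(1+x^2)^{1/2}$ and $\xi_\pm=\max(\pm\xi,0)$. The $L^2$ inner product is linear in its first argument. Our main equation is
\begin{equation}\label{FD}
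i\partial_tu=D\coth(\delta D)u+|u|^2u,\qquad t,x\in\R,
\end{equation}
where $\delta>0$. The operator $D\coth(\delta D)$ is the Dirichlet--to--Neumann operator of a strip of depth $\delta$, with the Dirichlet condition at the bottom. As $\delta\to\infty$, it converges in norm to $|D|$, and \eqref{FD} becomes the defocusing cubic half--wave equation
\begin{equation}\label{HW}
i\partial_tu=|D|u+|u|^2u .
\end{equation}
The relation between \eqref{FD} and \eqref{HW} is the same as the one between the intermediate long wave equation and the Benjamin--Ono equation. We shall also treat the semi--relativistic Schr\"odinger equation
\begin{equation}\label{SR}
i\partial_tu=\sqrt{1-\partial_x^2}\,u+|u|^{p-1}u,\qquad 1<p<3 .
\end{equation}

All three equations have the form
\begin{equation}\label{gen}
i\partial_tu=\omega(D)u+|u|^{p-1}u,\qquad 1<p\le3,
\end{equation}
with $\omega$ real and even. They conserve the mass $\|u\|_{L^2}^2$ and the energy
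$$E(u)=\la\omega(D)u,u\ra+\frac2{p+1}\int_\R|u|^{p+1}dx ,$$
so that trajectories are bounded in $H^{\frac12}$. If $u$ is a solution, so are $\overline{u(-t,x)}$ and $u(t,-x)$.

Every $u_0\in H^1(\R)$ generates a unique solution $u\in C(\R,H^1)\cap C^1(\R,L^2)$. Indeed, local solutions are obtained by contraction on a ball of $L^\infty_tH^1$ endowed with the $L^\infty_tL^2$ distance. They are global by Gronwall's lemma, because the inequality of \cite{BG80} gives $\|u\|_{L^\infty}^{p-1}\le C\log(2+\|u\|_{H^1})$. For \eqref{FD} and \eqref{HW}, higher Sobolev regularity persists for all times.

Given $r>0$, we denote by $X_r$ the space of $u\in H^1(\R)$ such that $\int\la x\ra^r|u|^2dx<\infty$. We equip it with the weighted \emph{energy} norm
$$\|u\|_{X_r}^2:=\|u\|_{H^{\frac12}}^2+\int_\R\la x\ra^r|u|^2dx .$$

\begin{definition}\label{def:turb}
Let $\alpha>0$. A solution $u$ is turbulent with exponent $\alpha$ if there exists $c>0$ such that
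\begin{equation}\label{cascade}
\int_{|\xi|\ge c|t|^\alpha}|\xi|\,|\hat u(t,\xi)|^2d\xi\ge c\qquad\text{for all }|t|\ge1/c .
\end{equation}
\end{definition}

For such a solution, a fixed amount of energy leaves every bounded frequency window and never comes back. In particular, for every $s>\frac12$,
$$\|u(t)\|_{H^s}\ge c_s|t|^{\alpha(s-\frac12)}\qquad\text{for all }|t|\ge1/c .$$

\subsection{Statement of the results}

The following theorem is the main result of the paper.

\begin{theorem}\label{main}
Let $r>0$. For every $\delta>0$, there exists an open subset $\mathcal U_\delta$ of $X_r$ with the following properties.
\begin{enumerate}
\item If $u_0\in\mathcal U_\delta$, the solution of \eqref{FD} is turbulent with exponent $\frac r{2(r+1)}$. If moreover $u_0\in\mathcal S(\R)$, it is turbulent with every exponent $\alpha<\frac12$.
\item The set $\mathcal U_\delta\cap\mathcal S(\R)$ is dense in the Schwartz space $\mathcal S(\R)$. Hence $\mathcal U_\delta$ is dense in $X_r$.
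\item Let $u_0$ be any nonzero element of $X_r$. Then $u_0\in\mathcal U_\delta$ for all sufficiently large $\delta$. For fixed $\delta$, $\lambda u_0\in\mathcal U_\delta$ for all sufficiently large $\lambda$.
\end{enumerate}
\end{theorem}

Thus the smooth data with bounded trajectories are nowhere dense, in contrast with the Szeg\H{o} flow. Turbulence survives perturbations which are small only in the weighted energy norm. It is detected by an explicit inequality between a localized momentum and a localized mass, see Theorem \ref{main2}.

The same criterion applies to the semi--relativistic equation.

\begin{theorem}\label{thm:SR}
Let $1<p<3$ and $r>\frac{p-1}{3-p}$. There exists a dense open subset of $X_r$ on which the solution of \eqref{SR} is turbulent with exponent $\frac{2r}{(p+1)(r+1)}$.
\end{theorem}

In infinite depth we obtain a weaker conclusion, but for all data.

\begin{theorem}\label{thm:HW}
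Let $u$ be the solution of \eqref{HW} with datum $u_0\in H^1(\R)$. Then
$$\lim_{t\to\pm\infty}\|u(t)\|_{L^q}=0\qquad\text{for every }2<q<\infty .$$
If $u_0\ne0$, then $\|\partial_xu(t)\|_{L^q}\to\infty$ as $t\to\pm\infty$, for every $1<q<2$.
\end{theorem}

Both effects are nonlinear, because the linear half--wave flow translates the positive and negative frequency parts of $u_0$ without changing their shape. In particular, none of the solitons and breathers of \cite{GG26} can persist forever under \eqref{HW}. The absence of traveling waves of speed at least $1$ was established, in the focusing case, in \cite{BGLV19}. An averaged decay result for the defocusing wave equation on the line was obtained in \cite{LT12}.

\begin{remark}
We do not prove that $H^s$ norms grow for \eqref{HW}. Our method requires the symbol $\omega$ to be analytic in a strip, and Theorem \ref{thm:HW} leaves open the possibility that a solution spreads in space at bounded frequency. The cubic case of \eqref{SR} is the excluded endpoint of the method. We do not claim that our exponents are optimal.
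\end{remark}

Several ideas below come from earlier work. Positive commutators involving the hyperbolic tangent are due to Howland \cite{How87} and Kato \cite{Kat91}. The monotonicity of the mass ahead of a moving point is in the spirit of Martel and Merle \cite{MM01}. That a loss of mass at fixed momentum forces Sobolev growth is the principle of \cite{GG20}, where the loss is caused by the damping. Pulses which narrow by radiating were described, for a different defocusing model, by Rumpf, Newell and Zakharov \cite{RNZ09}. Finally, Theorem \ref{thm:HW} uses an interaction Morawetz functional \cite{CKSTT04}, averaged logarithmically over scales as in \cite{Dod19}.

\subsection{Organization of the paper}
Section \ref{sec:comm} contains an exact commutator formula. In Section \ref{sec:prelim} we deduce from it the evolution laws of the mass and of the momentum ahead of the light cone. Theorems \ref{main} and \ref{thm:SR} are proved in Section \ref{sec:proof}. There we first show that the mass ahead of the cone decays at a polynomial rate, because otherwise it would drive too much momentum across the cone. This decay then limits the amount of momentum that can flow back. Section \ref{sec:HW} is devoted to Theorem \ref{thm:HW}.

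\section{Commutator formula}\label{sec:comm}

If $u$ solves \eqref{FD}, then $\delta^{1/2}u(\delta t,\delta x)$ solves \eqref{FD} with depth $1$. We therefore consider, until the end of Section \ref{sec:proof}, the two cases
\begin{equation}\label{cases}
\omega(\xi)=\xi\coth\xi,\quad\kappa=\frac\pi2,\qquad\text{and}\qquad\omega(\xi)=\la\xi\ra,\quad\kappa=1 .
\end{equation}
In both cases, $\omega$ is comparable to $\la\xi\ra$, and it extends holomorphically, with linear growth, to a strip wider than $|\Im\xi|\le\kappa/2$. We set
$$h(\xi):=\omega(\xi)-\xi,\qquad a(\xi):=-\frac2\kappa\Im h\Big(\xi+\frac{i\kappa}2\Big),$$
and
$$\phi(x):=\frac1{1+\mathrm e^{-\kappa x}},\qquad\chi(x):=\sqrt{\phi'(x)}=\frac{\sqrt\kappa}{2\cosh(\kappa x/2)} .$$
Note that
\begin{equation}\label{chi}
\int_\R\chi^2dx=1,\qquad\chi'=\kappa\Big(\frac12-\phi\Big)\chi,\qquad\widehat{\phi'}(\zeta)=\frac{\pi\zeta/\kappa}{\sinh(\pi\zeta/\kappa)} .
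\end{equation}

\begin{proposition}\label{prop:comm}
We have $\ i[h(D),\phi]=-\chi\,a(D)\,\chi$.
\end{proposition}

\begin{proof}
We have $\phi=\kappa^{-1/2}\chi\,\mathrm e^{\kappa x/2}$ and $1-\phi=\kappa^{-1/2}\chi\,\mathrm e^{-\kappa x/2}$. On $C_c^\infty(\R)$, a shift of the contour of integration gives $\mathrm e^{\pm\kappa x/2}h(D)\mathrm e^{\mp\kappa x/2}=h(D\pm i\kappa/2)$. Hence
\begin{align*}
[h(D),\phi]&=(1-\phi)h(D)\phi-\phi\,h(D)(1-\phi)\\
&=\frac1\kappa\,\chi\Big(h\Big(D-\frac{i\kappa}2\Big)-h\Big(D+\frac{i\kappa}2\Big)\Big)\chi .
\end{align*}
The formula follows since $h$ is real on the real axis. It extends to $H^1$ by density.
\end{proof}

The function $a$ measures how fast the frequency $\xi$ falls behind the light cone. We need the following properties.

\begin{lemma}\label{lem:a}
The function $a$ is positive, it is bounded below on $(-\infty,0]$, and
\begin{equation}\label{moderate}
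|a'(\xi)|\le Ca(\xi),\qquad a(\xi)\le C\mathrm e^{3|\xi-\eta|}a(\eta),\qquad\xi,\eta\in\R .
\end{equation}
Moreover,
\begin{equation}\label{gamma}
a(\xi)\le C_\gamma\la\xi_+\ra^{-\gamma},
\end{equation}
for every $\gamma>1$ if $\omega(\xi)=\xi\coth\xi$, and for $\gamma=2$ if $\omega(\xi)=\la\xi\ra$.
\end{lemma}

\begin{proof}
In the first case, $h(\xi)=2\xi/(\mathrm e^{2\xi}-1)$, and therefore
$$a(\xi)=\frac{2+\frac8\pi\xi\,\mathrm e^{2\xi}}{1+\mathrm e^{4\xi}} .$$
The numerator is at least $2-\frac4{\pi\mathrm e}>0$. So $a$ is comparable to $\la\xi_+\ra\mathrm e^{-2\xi_+}$, and $|a'|$ is bounded by a multiple of the same function.

In the second case, write $\sqrt{1+(\xi+i/2)^2}=A+iB$ with $A>0$. Then $a=1-2B$, $AB=\xi/2$ and $A^2-B^2=\xi^2+\frac34$, so that
$$(4A^2+1)(1-4B^2)=4 .$$
Hence $|B|<\frac12$, $A$ is comparable to $\la\xi\ra$, and $B$ has the sign of $\xi$. It follows that $a$ is comparable to $\la\xi_+\ra^{-2}$. Finally, $|a'(\xi)|\le2|h'(\xi+i/2)|\le C\la\xi_+\ra^{-2}$.

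In both cases, all the claims follow from these estimates.
\end{proof}

\begin{lemma}\label{lem:second}
For every $v\in L^2(\R)$,
$$|\la[a(D),\phi]v,v\ra|\le C\la a(D)v,v\ra .$$
\end{lemma}

\begin{proof}
On the Fourier side, the kernel of $[a(D),\phi]$ is
$$\frac1{2i\pi}\,\frac{a(\xi)-a(\eta)}{\xi-\eta}\,\widehat{\phi'}(\xi-\eta).$$
If $\zeta$ lies between $\xi$ and $\eta$, then \eqref{moderate} gives
$$|a'(\zeta)|\le C\big(\mathrm e^{3|\zeta-\xi|}a(\xi)\big)^{1/2}\big(\mathrm e^{3|\zeta-\eta|}a(\eta)\big)^{1/2}=C\mathrm e^{\frac32|\xi-\eta|}\sqrt{a(\xi)a(\eta)} .$$
Since $\pi/\kappa\ge2$, the function $\mathrm e^{\frac32|\zeta|}\widehat{\phi'}(\zeta)$ is integrable by \eqref{chi}. We conclude by Young's convolution inequality.
\end{proof}

\section{Preliminary results}\label{sec:prelim}

Let $u$ be an $H^1$ solution of \eqref{gen}, and let $\mom:=\Im(\overline u\,\partial_xu)$ be its momentum density. For $z\in\R$, we define the mass and the momentum ahead of the point $x=t+z$, and the mass near this point, by
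\begin{gather*}
M(t,z):=\int_\R\phi(x-t-z)|u(t,x)|^2dx,\qquad P(t,z):=\int_\R\phi(x-t-z)\,\mom(t,x)\,dx,\\
m(t,z):=-\partial_zM(t,z)=\int_\R\chi(x-t-z)^2|u(t,x)|^2dx .
\end{gather*}
It is convenient to work with
$$w(t,x):=u(t,x+t+z),\qquad v:=\chi w .$$
Then $m=\|v\|_{L^2}^2$ and $i\partial_tw=h(D)w+|w|^{p-1}w$. Moreover, $\psi:=\sqrt\phi$ is bounded and its derivative belongs to $\mathcal S(\R)$, and
\begin{equation}\label{Pbound}
M=\|\psi w\|_{L^2}^2,\qquad P=\la D(\psi w),\psi w\ra,\qquad|P|\le C\|u\|_{H^{\frac12}}^2 .
\end{equation}

\begin{proposition}\label{prop:flux}
There exists a constant $C_0\geq 0$ such that
\begin{align}
\partial_tM&=-\la a(D)v,v\ra\le0,\label{dM}\\
\partial_tP&\ge\frac{p-1}{p+1}\int_\R\chi^2|w|^{p+1}dx-\la(D+C_0)a(D)v,v\ra .\label{dP}
\end{align}
\end{proposition}

\begin{proof}
The nonlinearity does not contribute to $\partial_tM$, so \eqref{dM} follows from Proposition \ref{prop:comm}.

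Next, $P=\la\mathcal Aw,w\ra$ with $\mathcal A:=\frac12(\phi D+D\phi)=-i(\phi\,\partial_x+\frac12\phi')$, and $\partial_tP=2\Re\la\mathcal Aw,\partial_tw\ra$. The contribution of the nonlinearity is
\begin{equation}\label{nonlin}
2\Re\int_\R\Big(\phi\,\partial_xw+\frac12\phi'w\Big)|w|^{p-1}\overline w\,dx=\frac{p-1}{p+1}\int_\R\phi'|w|^{p+1}dx .
\end{equation}
By Proposition \ref{prop:comm}, the contribution of $h(D)$ is
$$\la i[h(D),\mathcal A]w,w\ra=-\Re\la a(D)v,\chi Dw\ra .$$
By \eqref{chi}, $\chi Dw=Dv+i\kappa(\frac12-\phi)v$. This contribution is therefore equal to
$$-\la Da(D)v,v\ra+\frac\kappa2\la i[a(D),\phi]v,v\ra,$$
and Lemma \ref{lem:second} gives \eqref{dP}.
\end{proof}

The last term in \eqref{dP} is the momentum which flows back into the cone. The next lemma says that, up to a small error, it is at most $\Lambda$ times the mass which flows back. Given $\gamma$ as in \eqref{gamma}, we set
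\begin{equation}\label{beta0}
k:=\frac{p+1}2,\qquad\beta_0:=\frac{p-1}{(p+1)(\gamma-1)} .
\end{equation}

\begin{lemma}\label{lem:key}
There exist $c,C>0$ such that, for every $\Lambda\ge1$,
\begin{equation}\label{key}
\partial_tP-\Lambda\,\partial_tM\ge c\,m^k-C\Lambda^{-1/\beta_0} .
\end{equation}
\end{lemma}

\begin{proof}
Since $\chi^2dx$ is a probability measure, $\int\chi^2|w|^{p+1}dx\ge m^k$. By \eqref{gamma}, distinguishing the cases $\xi+C_0\le\Lambda$ and $\xi+C_0>\Lambda$, we have
$$(\xi+C_0)a(\xi)\le\Lambda a(\xi)+C\Lambda^{1-\gamma},\qquad\xi\in\R .$$
Hence Proposition \ref{prop:flux} yields
$$\partial_tP-\Lambda\,\partial_tM\ge\frac{p-1}{p+1}m^k-C\Lambda^{1-\gamma}m .$$
The conjugate exponent of $k$ is $\frac{p+1}{p-1}$, and \eqref{key} follows from Young's inequality.
\end{proof}

We close this section with the local conservation law of the energy in the cubic case. It is valid for $\omega(\xi)=|\xi|$ too. For a real function $\varphi\in W^{1,\infty}(\R)$, set
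$$E_\varphi(u):=\Re\la\varphi\,\omega(D)u,u\ra+\frac12\int_\R\varphi|u|^4dx .$$

\begin{lemma}\label{lem:energy}
If $p=3$, then
$$\frac d{dt}E_\varphi(u)=\Re\la i[\omega(D),\varphi]u,\ \omega(D)u+|u|^2u\ra .$$
\end{lemma}

\begin{proof}
The derivative equals
$$\Re\la[\omega(D),\varphi]u,\partial_tu\ra+2\Re\la\varphi\,(\omega(D)u+|u|^2u),\partial_tu\ra .$$
Since $\omega(D)u+|u|^2u=i\partial_tu$, the second term vanishes and the first has the stated form.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We fix $r>0$ and set
$$\alpha:=\frac r{k(r+1)}=\frac{2r}{(p+1)(r+1)}<1 .$$
Throughout this section we assume that
\begin{equation}\label{cond}
\beta_0<\alpha .
\end{equation}
In finite depth, this is achieved by choosing $\gamma$ large. For equation \eqref{SR}, it is equivalent to $r>\frac{p-1}{3-p}$. We then define
\begin{equation}\label{beta}
\beta:=\beta_0\,\frac{1+\alpha}{1+\beta_0}\in(\beta_0,\alpha),\qquad\theta:=1-\frac\beta\alpha\in(0,1),
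\end{equation}
so that $\beta/\beta_0-1=\alpha-\beta$. In finite depth, $\theta\to1$ as $\gamma\to\infty$.

For $u_0\in X_r$, we put
$$H:=1+E(u_0)+\int_\R\la x\ra^r|u_0|^2dx .$$
Constants denoted by $c$ or $C$ depend only on $\omega$, $p$, $r$ and $\gamma$, unless otherwise stated. The following statement is the quantitative form of our results.

\begin{theorem}\label{main2}
Let $\omega$ be as in \eqref{cases} and assume \eqref{cond}. There exists $C_*>0$ such that, for every $u_0\in X_r$, $z\ge0$, $t_0\ge0$ and $t>0$, the solution of \eqref{gen} satisfies
\begin{align}
M(t_0+t,z)&\le C_*H\,t^{-\alpha},\label{decay}\\
P(t_0+t,z)&\ge P(t_0,z)-C_*H^{1-\theta}M(t_0,z)^\theta .\label{persist}
\end{align}
If, for some $t_0\ge0$ and $z\ge0$,
\begin{equation}\label{criterion}
P(t_0,z)>C_*H^{1-\theta}M(t_0,z)^\theta,
\end{equation}
then $\liminf_{t\to+\infty}P(t,z)>0$. The latter property implies that \eqref{cascade} holds, with exponent $\alpha$, for large positive times.
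\end{theorem}

To prove \eqref{decay} and \eqref{persist}, we use only two properties of the solution. First, by \eqref{Pbound} and the conservation of the energy,
\begin{equation}\label{PH}
|P(t,z)|\le CH,\qquad M(t,z)\le H .
\end{equation}
Second, $\phi(x-Z)\le CZ^{-r}\la x\ra^r$ for $Z>0$, and $M$ is nonincreasing in $t$ and in $z$. Hence
\begin{equation}\label{tail}
M(t,z+Z)\le CHZ^{-r},\qquad t\ge0,\quad z\ge0,\quad Z>0 .
\end{equation}
These properties are preserved by the translations $t\mapsto t+t_0$ and $z\mapsto z+z_0$ with $t_0,z_0\ge0$. So we may assume $t_0=0$ and $z=0$, and we write $M(t)=M(t,0)$, $P(t)=P(t,0)$.

\subsection{Decay of the mass ahead of the cone}

Let $T\ge1$ and $z\ge0$. We integrate \eqref{key} over $[T/2,T]$ with $\Lambda=T^{\beta_0}$. Using \eqref{PH} and $M(T/2,z)\le M(T/2)$, we get
$$\frac2T\int_{T/2}^Tm(t,z)^k\,dt\le CA,\qquad A:=\frac{H+T^{\beta_0}M(T/2)}T .$$
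By H\"older's inequality, the average of $m(\cdot,z)$ over $[T/2,T]$ is at most $CA^{1/k}$. For $Z>0$ and $t\in[T/2,T]$, we have
$$M(T)\le M(t)=\int_0^Zm(t,z)\,dz+M(t,Z).$$
Averaging in $t$ and using \eqref{tail}, we obtain $M(T)\le CZA^{1/k}+CHZ^{-r}$. The choice $Z^{r+1}=HA^{-1/k}$ gives
$$M(T)\le CH^{\frac1{r+1}}A^\alpha .$$
Set $\mu(T):=T^\alpha M(T)/H$. Since $\beta_0<\alpha$, we have $A\le CHT^{-1}(1+\mu(T/2))$. Since $\frac1{r+1}+\alpha\le1$ and $H\ge1$, it follows that
$$\mu(T)\le C\big(1+\mu(T/2)\big)^\alpha,\qquad T\ge1 .$$
On the other hand, $\mu\le1$ on $[0,1]$. As $\alpha<1$, there is $K\ge1$ such that $C(1+K)^\alpha\le K$. By induction on dyadic intervals, $\mu\le K$ everywhere. This proves \eqref{decay}.

\subsection{Persistence of the momentum}

We may assume $M(0)>0$. Define $T_0\ge1$ by $M(0)=HT_0^{-\alpha}$. Combining \eqref{decay} with $M(t)\le M(0)$, we have
$$M(t)\le CH(T_0+t)^{-\alpha},\qquad t\ge0 .$$
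We now apply \eqref{key} with $\Lambda=\Lambda(t):=(T_0+t)^\beta$. Since $\beta/\beta_0=1+\alpha-\beta$ and $H\ge1$,
$$\frac d{dt}\big(P-\Lambda M\big)\ge-C\Lambda^{-1/\beta_0}-\Lambda'M\ge-CH(T_0+t)^{\beta-\alpha-1} .$$
The right hand side is integrable because $\beta<\alpha$. Therefore
$$P(t)\ge P(t)-\Lambda(t)M(t)\ge P(0)-T_0^\beta M(0)-CHT_0^{\beta-\alpha} .$$
Finally, $T_0^\beta M(0)=HT_0^{\beta-\alpha}=H^{1-\theta}M(0)^\theta$. This proves \eqref{persist}.

\subsection{The transfer to high frequencies}

If \eqref{criterion} holds, then \eqref{persist} shows that $\liminf_{t\to+\infty}P(t,z)>0$. Assume the latter property, and choose $\ell>0$ such that $P(t,z)\ge2\ell$ for large $t$. In this subsection, constants may depend on the solution.

Set $N:=c_0t^\alpha$. By \eqref{Pbound}, the frequencies $|\xi|\le N$ of $\psi w$ contribute at most $NM(t,z)$ to $P(t,z)$. By \eqref{decay}, this is at most $\ell$ if $c_0$ is small enough. Hence, for large $t$,
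$$\ell\le\big\|\,|D|^{\frac12}\mathbf 1_{|D|\ge N}(\psi w)\big\|_{L^2}^2 .$$
Split $w=w_{\rm lo}+w_{\rm hi}$ at the frequency $N/2$. Multiplication by $\psi$ is bounded on $H^{\frac12}$, so $\|\psi w_{\rm hi}\|_{H^{\frac12}}\le C\|\,|D|^{\frac12}w_{\rm hi}\|_{L^2}$ for $N\ge1$. For $|\xi|\ge N$ and $|\eta|\le N/2$, we have
$$|\xi|^{\frac12}|\hat\psi(\xi-\eta)|\le CN^{-\frac12}|\widehat{\psi'}(\xi-\eta)|,$$
so that $\|\,|D|^{\frac12}\mathbf 1_{|D|\ge N}(\psi w_{\rm lo})\|_{L^2}\le CN^{-\frac12}$. Since $|\hat w|=|\hat u|$, we conclude that
$$\ell\le C\int_{|\xi|\ge N/2}|\xi|\,|\hat u(t,\xi)|^2d\xi+\frac CN .$$
This gives \eqref{cascade} for large positive times, and Theorem \ref{main2} is proved.\qed

\medskip

We can now define the open set. Let us say that $u_0\in X_r$ is \emph{escaping} if
$$\liminf_{t\to+\infty}P(t,z)>0\quad\text{for some }z\ge0,$$
either for the solution $u$ or for the reflected solution $u(t,-x)$. This notion does not involve $r$ or $\gamma$. Let $\mathcal U^+$ be the interior in $X_r$ of the set of escaping data. We put
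$$\mathcal U^-:=\{\overline{u_0}:\ u_0\in\mathcal U^+\},\qquad\mathcal U:=\mathcal U^+\cap\mathcal U^- .$$
By Theorem \ref{main2} and time reversal, every datum in $\mathcal U$ gives a turbulent solution with exponent $\alpha$. If this datum belongs to $\mathcal S(\R)$, we may apply the last assertion of Theorem \ref{main2} with $r$ arbitrarily large.

In finite depth, we take $\mathcal U_1:=\mathcal U$, and $\mathcal U_\delta$ is deduced from $\mathcal U_1$ by scaling. Since $p=3$ gives $\alpha=\frac r{2(r+1)}$, assertion (1) of Theorem \ref{main} is proved.

\subsection{Density}\label{sec:density}

The quantities $H$, $M(0,z)$ and $P(0,z)$ are continuous on $X_r$. Therefore a datum which satisfies \eqref{criterion} with $t_0=0$ belongs to $\mathcal U^+$.

Let $u_0\in C_c^\infty(\R)$, and let $g\in C_c^\infty(\R)$ be real valued and nonzero. Choose $\nu$ such that
\begin{equation}\label{nu}
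2(1-\theta)<\nu<2 .
\end{equation}
For small $\e>0$, set
$$z_\e:=\frac4\kappa\log\frac1\e,\qquad u_0^\e(x):=u_0(x)+\e\,\mathrm e^{i\e^{-\nu}x}g(x-z_\e).$$
In this subsection, constants may depend on $u_0$ and $g$. The two terms of $u_0^\e$ have disjoint supports, and $\phi(x-z_\e)\le C\e^4$ on the support of $u_0$. For the datum $u_0^\e$, we thus have
$$M(0,z_\e)\le C\e^2,\qquad P(0,z_\e)\ge c\,\e^{2-\nu}-C\e^4 .$$
Moreover, for all $s,j\ge0$,
\begin{equation}\label{small}
\|\la x\ra^j(u_0^\e-u_0)\|_{H^s}\le C_{s,j}\,\e^{1-\nu s}|\log\e|^j .
\end{equation}
Since $\nu<2$, $u_0^\e$ tends to $u_0$ in $X_r$, and $H$ stays bounded. Since $2-\nu<2\theta$, the inequality \eqref{criterion} holds with $t_0=0$ and $z=z_\e$ when $\e$ is small. Hence $u_0^\e\in\mathcal U^+$.

In finite depth, we may take $\theta$ arbitrarily close to $1$, and then $\nu$ arbitrarily small. By \eqref{small}, $u_0^\e$ can thus be placed in any given neighborhood of $u_0$ in $\mathcal S(\R)$. As $C_c^\infty(\R)$ is dense in $\mathcal S(\R)$, the set $\mathcal U^+\cap\mathcal S(\R)$ is open and dense in $\mathcal S(\R)$. The same is true for $\mathcal U^-$, hence for $\mathcal U$. This proves assertion (2) of Theorem \ref{main}.

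\subsection{Large depth and large amplitude}

Here $\omega(\xi)=\xi\coth\xi$ and $p=3$. The total momentum of the datum may now vanish, so we must show that the flow creates momentum on one side.

\begin{proposition}\label{prop:large}
For every $\eta\in(0,1)$, there exists $\e>0$ such that every $u_0\in X_r$ satisfying
\begin{equation}\label{large}
E_{\chi^2}(u_0)>\eta H,\qquad\|u_0\|_{L^2}^2+\Big|\int_\R(2\phi-1)\Im(\overline{u_0}\,\partial_xu_0)\,dx\Big|<\e H
\end{equation}
belongs to $\mathcal U$.
\end{proposition}

\begin{proof}
The conditions \eqref{large} are open in $X_r$ and invariant under complex conjugation. So it suffices to prove that $u_0$ is escaping. Denote by $P(t)$ and $\tilde P(t)$ the quantity $P(t,0)$ computed for $u(t,x)$ and for $u(t,-x)$ respectively. Since $\phi(-x)=1-\phi(x)$,
$$P(0)+\tilde P(0)=\int_\R(2\phi-1)\Im(\overline{u_0}\,\partial_xu_0)\,dx\ge-\e H .$$

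By Lemma \ref{lem:a}, $-(\xi+C_0)a(\xi)\ge c\,\xi_--C$. Let $\Pi_\pm$ be the projectors onto positive and negative frequencies, and let $\chi_t(x):=\chi(x-t)$. Applying \eqref{dP} to both solutions, we get
\begin{align*}
P'+\tilde P'\ge{}&\ c\,\|\Pi_-(\chi_tu)\|_{\dot H^{\frac12}}^2+c\,\|\Pi_+(\chi_{-t}u)\|_{\dot H^{\frac12}}^2\\
&+\frac12\int_\R\chi_t^2|u|^4dx-C\|u_0\|_{L^2}^2 .
\end{align*}
For $0\le t\le1$, we have $\|\chi_{\pm t}-\chi\|_{W^{1,\infty}}\le Ct$ and $\chi_t\ge c\chi$. The commutator $[\omega(D),\chi]$ is bounded on $L^2$, so that
$$E_{\chi^2}(u)\le\|\chi u\|_{\dot H^{\frac12}}^2+\frac12\int_\R\chi^2|u|^4dx+C\|u_0\|_{L^2}^2 .$$
Consequently, for $0\le t\le1$,
$$P'+\tilde P'\ge c\,E_{\chi^2}(u(t))-CtH-C\e H .$$
The function $\omega$ is a symbol of order $1$. Hence $[\omega(D),\chi^2]$ is a pseudodifferential operator of order $0$, which is bounded on $H^{\frac12}$ and on $L^4$. Lemma \ref{lem:energy} then gives
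$$\Big|\frac d{dt}E_{\chi^2}(u)\Big|\le C\big(\|u\|_{H^{\frac12}}^2+\|u\|_{L^4}^4\big)\le CH .$$
Integrating, we obtain
$$P(t)+\tilde P(t)\ge(c\,\eta\,t-Ct^2-C\e)H,\qquad0\le t\le1 .$$
Take for $t_0$ a small multiple of $\eta$, and then $\e$ much smaller than $\eta^2$. One of the two numbers $P(t_0)$, $\tilde P(t_0)$ is at least $c\,\eta^2H$. For the corresponding solution, $M(t_0,0)\le\e H$, and the right hand side of \eqref{criterion} is at most $C_*\e^\theta H$. So \eqref{criterion} holds if $\e$ is small enough.
\end{proof}

Let $u_0\in X_r$ be nonzero. Recall that
$$E_{\chi^2}(f)\ge\frac12\int_\R\chi^2|f|^4dx-C\|f\|_{L^2}^2,$$
because $\omega\ge0$ and $[\omega(D),\chi]$ is bounded on $L^2$.

For the datum $\lambda u_0$ with $\lambda\to\infty$, both $H$ and $E_{\chi^2}$ are of order $\lambda^4$, while the left hand side of the second inequality in \eqref{large} is $O(\lambda^2)$. Hence $\lambda u_0\in\mathcal U_1$ for large $\lambda$. The case of any fixed depth follows by scaling.

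Next, $u_0\in\mathcal U_\delta$ means that $\delta^{1/2}u_0(\delta x)\in\mathcal U_1$. For this datum, as $\delta\to\infty$, both $H$ and $E_{\chi^2}$ are of order $\delta$. Its mass is constant, and the integral in \eqref{large} equals
$$\delta\int_\R\big(2\phi(x/\delta)-1\big)\Im(\overline{u_0}\,\partial_xu_0)\,dx=o(\delta)$$
by dominated convergence. Proposition \ref{prop:large} applies again. This proves assertion (3) and completes the proof of Theorem \ref{main}.\qed

\subsection{Proof of Theorem \ref{thm:SR}}

Take $\omega(\xi)=\la\xi\ra$ and $\gamma=2$. The assumption on $r$ is \eqref{cond}, so Theorem \ref{main2} applies, and the data in the open set $\mathcal U$ give turbulent solutions with exponent $\alpha$. Since $\theta>0$, there exists $\nu$ satisfying \eqref{nu}. Section \ref{sec:density} then shows that every element of $C_c^\infty(\R)$ is a limit in $X_r$ of elements of $\mathcal U^+$. Thus $\mathcal U^+$ and $\mathcal U^-$ are open and dense in $X_r$, and so is their intersection.\qed

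\section{Proof of Theorem \ref{thm:HW}}\label{sec:HW}

In this section $\omega(\xi)=|\xi|$, $p=3$, and constants may depend on the mass and on the energy of $u_0$. By time reversal, it is enough to consider $t\to+\infty$. We use the notation
$$\rho:=|u|^2,\qquad\rho_\pm:=|\Pi_\pm u|^2,\qquad e_\pm:=\big||D|^{\frac12}\Pi_\pm u\big|^2,$$
$$e:=e_++e_-+\frac12|u|^4,\qquad W(t):=\frac12\int_\R|u|^4dx,\qquad[\varphi]:=\|\hat\varphi\|_{L^1} .$$
Thus $\int e\,dx=E(u_0)$.

\subsection{Local conservation laws}

\begin{lemma}\label{lem:local}
Let $\varphi$ be a smooth, real and bounded function with $\varphi'\in L^1$ and $[\varphi']+[\varphi'']<\infty$. Then
\begin{align}
\int\varphi\,\mom\,dx&=\int\varphi\,(e_+-e_-)\,dx+O([\varphi']),\label{L1}\\
E_\varphi(u)&=\int\varphi\,e\,dx+O([\varphi']),\label{L2}\\
\frac d{dt}\int\varphi\,\mom\,dx&=\int\varphi'e\,dx+O([\varphi'']),\label{L3}\\
\frac d{dt}E_\varphi(u)&=\int\varphi'\,\mom\,dx+O\big([\varphi']\,W^{\frac14}\big),\label{L4}\\
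\frac d{dt}\int\varphi\,\rho\,dx&=\int\varphi'(\rho_+-\rho_-)\,dx+O\big(\mathcal R(\varphi')\big),\label{L5}\\
\int\varphi'\rho\,dx&=\int\varphi'(\rho_++\rho_-)\,dx+O\big(\mathcal R(\varphi')\big),\label{L6}
\end{align}
where
$$\mathcal R(\varphi'):=\iint_{\xi\eta<0}|\widehat{\varphi'}(\xi-\eta)|\,|\hat u(\xi)|\,|\hat u(\eta)|\,d\xi\,d\eta .$$
\end{lemma}

\begin{proof}
Each quadratic term has the form
$$\frac1{(2\pi)^2}\iint\hat f(\xi-\eta)\,K(\xi,\eta)\,\hat u(\eta)\overline{\hat u(\xi)}\,d\xi\,d\eta,\qquad f=\varphi\ \text{ or }\ f=\varphi' .$$
If $|K|\le C|\xi-\eta|$, such a term is $O([f'])$, by Young's inequality and the conservation of the mass.

The kernel $K$ equals $\frac{\xi+\eta}2$ for $\int f\,\mom$, and $\frac{|\xi|+|\eta|}2$ for $\Re\la f|D|u,u\ra$. For $\int fe_\pm$, it equals $\sqrt{\xi\eta}$ if $\pm\xi>0$ and $\pm\eta>0$, and $0$ otherwise. Comparing these kernels, we obtain \eqref{L1} and \eqref{L2}.

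The commutator $i[|D|,\varphi]$ corresponds to $f=\varphi'$ and to
$$K_0(\xi,\eta)=\frac{|\xi|-|\eta|}{\xi-\eta} .$$
This kernel is bounded by $1$, and equals the common sign of $\xi$ and $\eta$ when $\xi\eta>0$. This gives \eqref{L5}, while \eqref{L6} is immediate.

In \eqref{L3}, the nonlinear contribution is $\frac12\int\varphi'|u|^4$, as in \eqref{nonlin}. The linear contribution has the kernel $\frac{\xi+\eta}2K_0$. It equals $\frac{|\xi|+|\eta|}2$ when $\xi\eta>0$, and is at most $\frac12|\xi-\eta|$ in modulus otherwise. This proves \eqref{L3}.

Finally, we apply Lemma \ref{lem:energy}. The quadratic part has the kernel $\frac{|\xi|+|\eta|}2K_0=\frac{\xi+\eta}2$. The quartic part is bounded by $C[\varphi']\,\|u\|_{L^2}\|u\|_{L^6}^3$, and $\|u\|_{L^6}^3\le\|u\|_{L^4}\|u\|_{L^8}^2\le CW^{\frac14}$. This proves \eqref{L4}.
\end{proof}

\subsection{Decay in time average}

\begin{proposition}\label{prop:avg}
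For $T\ge2$, $\ \displaystyle\frac1T\int_0^TW(t)^2dt\le\frac C{\log T}$.
\end{proposition}

\begin{proof}
For $R\ge1$, let $\varphi(x):=R\arctan(x/R)$. Then $\widehat{\varphi'}(\zeta)=\pi R\,\mathrm e^{-R|\zeta|}$. Hence $[\varphi']\le C$, $[\varphi'']\le C/R$, and, for all translates of $\varphi$,
$$\mathcal R(\varphi')\le C\e_R(t),\qquad\e_R(t):=R\Big(\int_\R\mathrm e^{-R|\xi|}|\hat u(t,\xi)|\,d\xi\Big)^2 .$$
By Hilbert's inequality,
\begin{equation}\label{hilbert}
\int_0^\infty\e_R(t)\,\frac{dR}R=\iint\frac{|\hat u(t,\xi)|\,|\hat u(t,\eta)|}{|\xi|+|\eta|}\,d\xi\,d\eta\le C .
\end{equation}
Consider
$$I(t):=\iint\varphi(x-y)\,\mom(t,x)\,\rho(t,y)\,dx\,dy .$$
By \eqref{L1}, $|I|\le CR$. The derivative of $I$ is the sum of two terms.

When the derivative falls on $\mom$, \eqref{L3} and \eqref{L6} give
$$\int(e_++e_-)\,\varphi'*(\rho_++\rho_-)\,dx+\frac12\int|u|^4\,\varphi'*\rho\,dx+O\Big(\frac1R+\e_R\Big).$$

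When it falls on $\rho$, we get $\int g\,\mom\,dx$ with $g:=\partial_t(\varphi*\rho)$. By \eqref{L5},
$$g=-\varphi'*(\rho_+-\rho_-)+O(\e_R)$$
uniformly in $x$. Since $|K_0|\le1$, we also have $|\hat g|\le C|\widehat{\varphi'}|$, so that $[g']\le C/R$. By \eqref{L1}, this second term equals
$$-\int(e_+-e_-)\,\varphi'*(\rho_+-\rho_-)\,dx+O\Big(\frac1R+\e_R\Big).$$

The sum of the terms containing $e_\pm$ is $2\int(e_+\,\varphi'*\rho_-+e_-\,\varphi'*\rho_+)\,dx\ge0$. Moreover, $\varphi'\ge\frac12$ on $[-1,1]$. Setting $J_n:=[n,n+1]$, we infer
$$I'(t)\ge\frac14\sum_{n\in\mathbb Z}\|u\|_{L^4(J_n)}^4\|u\|_{L^2(J_n)}^2-\frac CR-C\e_R(t).$$
The Gagliardo--Nirenberg inequality on $J_n$ gives
$$\|u\|_{L^4(J_n)}^4\le C\,\|u\|_{L^4(J_n)}^2\|u\|_{L^2(J_n)}\|u\|_{H^{\frac12}(J_n)} ,$$
and $\sum_n\|u\|_{H^{\frac12}(J_n)}^2\le C$. By the Cauchy--Schwarz inequality, the sum in the lower bound for $I'$ is therefore at least $cW^2$. Hence
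$$\frac1T\int_0^TW^2dt\le C\Big(\frac RT+\frac1R+\frac1T\int_0^T\e_R(t)\,dt\Big).$$
We integrate this inequality over $1\le R\le T$ against $dR/R$, and we use \eqref{hilbert}.
\end{proof}

\subsection{Decay for all times}

Fix $\eta>0$. In what follows, $o(1)$ refers to $T\to\infty$ with $\eta$ fixed.

We first show that almost no energy lies far outside the light cone. Let $\Theta$ be smooth and nondecreasing, with $\Theta=0$ on $(-\infty,0]$ and $\Theta=1$ on $[1,\infty)$. Set $\varphi_t(x):=\Theta\big(\frac{x-t}{\eta T}\big)$. By \eqref{L4}, and by \eqref{L1} and \eqref{L2} applied to $\varphi_t'$,
$$\frac d{dt}E_{\varphi_t}(u)=-\int\varphi_t'\Big(2e_-+\frac12|u|^4\Big)dx+O\Big(\frac{W^{1/4}}{\eta T}+\frac1{\eta^2T^2}\Big).$$
The first term is nonpositive. By Proposition \ref{prop:avg}, the integral of the remainder over $[0,T]$ is $o(1)$. Moreover, $E_{\varphi_0}(u_0)=o(1)$ by dominated convergence. Using \eqref{L2}, and arguing in the same way for the reflected solution, we obtain
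\begin{equation}\label{exterior}
\sup_{0\le t\le T}\int_{|x|\ge(1+\eta)T}e(t,x)\,dx=o(1).
\end{equation}

Next, let $\Phi$ be smooth and odd, with $0\le\Phi'\le1$, $\Phi'=1$ on $[0,1+\eta]$ and $\Phi'=0$ on $[1+2\eta,\infty)$. We apply \eqref{L3} to $\varphi(x):=T\Phi(x/T)$, for which $[\varphi']=O(1)$ and $[\varphi'']=O(1/T)$. In view of \eqref{exterior},
$$\frac1T\int\varphi\,\mom(T,x)\,dx-\frac1T\int\varphi\,\mom(0,x)\,dx=E(u_0)+o(1).$$
The second term on the left is $o(1)$ by dominated convergence. By \eqref{L1}, the first one is at most $(1+2\eta)(E(u_0)-W(T))+o(1)$. Therefore
$$\limsup_{T\to\infty}W(T)\le2\eta\,E(u_0).$$
Since $\eta$ is arbitrary, $\|u(t)\|_{L^4}\to0$. The solution is bounded in $H^{\frac12}$, hence in $L^q$ for every $2\le q<\infty$. By interpolation, $\|u(t)\|_{L^q}\to0$ for every $2<q<\infty$.

Finally, assume $u_0\ne0$. Let $1<q<2$, and let $q'$ be the conjugate exponent. Since the Hilbert transform is bounded on $L^q$,
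$$E(u_0)-W(t)=\la|D|u(t),u(t)\ra\le C_q\|\partial_xu(t)\|_{L^q}\|u(t)\|_{L^{q'}} .$$
The left hand side tends to $E(u_0)>0$ and $\|u(t)\|_{L^{q'}}\to0$. Hence $\|\partial_xu(t)\|_{L^q}\to\infty$, and Theorem \ref{thm:HW} is proved.\qed

\end{document}
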